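\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\gm}{g_{\mathrm{mod}}}
\newcommand{\gf}{g_{\mathrm{flat}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
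\numberwithin{equation}{section}

\title{Examples of Einstein limit spaces without manifold points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large $k$, we construct closed simply connected Einstein manifolds $(M_j^{2k+1},g_j)$ with $\Ric_{g_j}=2k\,g_j$ that collapse to a compact $k$-rectifiable space in which every nonempty open set has infinitely generated homology. In particular, no nonempty open subset of the limit is a topological manifold. The normalized $L^{(k-2)/2}$ norm of the curvature stays bounded along the sequence. Complete Ricci-flat and negative Einstein examples follow. The main tool is a surgery theorem for Einstein metrics, which inserts a family of Riemannian Schwarzschild metrics along a weighted minimal submanifold.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider a measured Gromov--Hausdorff limit
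\begin{equation}
(M_j^n,g_j,\nu_j,p_j)\stackrel{GH}{\longrightarrow}(X,d,\nu,p),\qquad \Ric_{g_j}\geq -(n-1),
\end{equation}
where $\nu_j$ is the normalized volume measure. By Cheeger--Colding \cite{CC} and Colding--Naber \cite{CoN}, the space $X$ is $k$-rectifiable for a unique integer $k\leq n$, its rectifiable dimension.

Without collapse, $X$ is a topological manifold on a dense open set \cite{CC}. If in addition the metrics $g_j$ are Einstein, then $X$ is smooth outside a closed set of codimension four, by Cheeger--Naber \cite{ChN}.

For collapsed limits, the existence of a manifold structure is \cite[Open Problem 3.4]{Naber}. Such a structure exists for $k=1$ by Honda \cite{Honda}, and for $k=2$ by Bru\`e--Deng \cite{BD}. In contrast, Hupp--Naber--Wang \cite{HNW} found limits with $k=4$ in which no nonempty open set is a manifold. Zhou extended this to $k=3$ \cite{Zhou1}, and showed for $k\geq6$ that the manifolds $M_j$ can all be diffeomorphic \cite{Zhou2}.

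These examples are obtained by local modifications of warped products, using the room in a strict lower Ricci bound. Einstein metrics are real analytic and allow no such modifications. There are also positive results for them. Building on Cheeger--Tian \cite{CT}, Naber--Tian \cite{NT} proved that collapsed limits of Einstein $4$-manifolds with bounded Euler characteristic are smooth orbifolds outside a finite set. This leaves the following basic problem.

\begin{question}\label{q}
Does every collapsed limit of Einstein manifolds contain a nonempty open set that is a topological manifold?
\end{question}

Zhou \cite[Question 1.3]{Zhou2} asks this for a fixed manifold, with bounded diameter and bounded normalized $L^p$ norm of the curvature. We show that the answer to Question \ref{q} is negative. Let $\Delta^k=\{x\in\sphere^k:x_i\geq0\text{ for all }i\}$.

\begin{thm}\label{main}
There is $k_0$ with the following property. For every $k\geq k_0$ and $\eta>0$, there are closed simply connected manifolds $(M_j^{2k+1},g_j)$ with $\Ric_{g_j}=2k\,g_j$ that converge in the measured Gromov--Hausdorff sense to a compact space $(X,d,\nu)$, such that:
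\begin{enumerate}[\rm (i).]
\item $X$ has rectifiable dimension $k$, and $d_{GH}(X,\Delta^k)\leq\eta$.
\item The Weyl tensors satisfy $\int_{M_j}|W_{g_j}|^{(k-2)/2}\,d\nu_j\leq\eta$, where $\nu_j(M_j)=1$.
\item For every nonempty open set $U\subset X$, the image of $H_{k-2}(U;\Z)\to H_{k-2}(X;\Z)$ has infinite rank.
\end{enumerate}
In particular, no nonempty open subset of $X$ is locally contractible, and none is a topological manifold.
\end{thm}

The sign of the Einstein constant does not matter.

\begin{coro}\label{signs}
For each $\lambda\in\{-1,0,1\}$ and every sufficiently large $n$, there are complete $n$-manifolds with $\Ric_{g_j}=\lambda g_j$ whose pointed limit has no nonempty open subset that is a topological manifold.
\end{coro}

\begin{rmk}
Given $p<\infty$, take $k\geq 2p+2$ in Theorem \ref{main}. Then the Einstein, diameter and curvature hypotheses of \cite[Question 1.3]{Zhou2} all hold. Our surgeries change the topology of $M_j$, so the version of that question with one fixed manifold remains open. We have not tried to optimize $k_0$. The examples for $\lambda\leq0$ are noncompact.
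\end{rmk}

The analytic input is a surgery theorem for Einstein metrics, Theorem \ref{surgery}, which draws on several earlier ideas. Anderson used Riemannian Schwarzschild metrics to change the topology of collapsed manifolds with almost vanishing Ricci curvature \cite{And1}. Black hole metrics also underlie Einstein Dehn filling \cite{And2,Bam}. Our balancing functional is the stationary blackfold action of Emparan--Harmark--Niarchos--Obers \cite{EHNO}, and our expansion is similar in spirit to Hintz's Lorentzian construction \cite{Hintz}. Resonances like the ones we meet occur in the work of Malchiodi--Montenegro \cite{MM} and Mazzeo--Pacard \cite{MP}. For recent four-dimensional constructions with continuous symmetry and positive Einstein constant, see \cite{BL,LR,LS,Oz,Static}. The scheme of inserting topology at a dense set of places and passing to the limit is that of \cite{HNW,Zhou1,Zhou2}.

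Section \ref{outline} describes the construction, and Section \ref{prelim} contains the preliminary material. The surgery theorem is proved in Section \ref{local} and iterated in Section \ref{sequence}. Theorem \ref{main} and Corollary \ref{signs} are proved in Section \ref{proof}.

\section{Outline of the construction}\label{outline}

\subsection{Topological part}
All our manifolds carry an action of a $(k+1)$-torus. We start from the round sphere $\sphere^{2k+1}$, whose orbit space is $\Delta^k$. A surgery has three steps:
\begin{itemize}
\item divide by a large cyclic subgroup $\Z_p$ of a circle in the torus;
\item remove the preimage of a thin neighborhood of a point or an arc in the orbit space, called the core;
\item collapse the circle along the new boundary.
\end{itemize}
Thus the orbit spaces form a decreasing sequence $\Delta^k=X_0\supset X_1\supset\cdots$, while the orbits shrink. The limit is $X=\bigcap X_j$. We drill a closed loop of tunnels through every open set. Small $(k-2)$-spheres linking these loops give the homology classes in Theorem \ref{main}.

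\subsection{Geometric part}
Transversally to the core, the new metric is a Schwarzschild metric of size comparable to $1/p$. There are two difficulties.

First, the core must be in equilibrium: it has to be critical for a weighted volume. Point cores are attracted to the holes already made, so one cannot expect to place them densely. Arcs in equilibrium are geodesics of a conformal metric, and they can pass arbitrarily close to a hole. Their ends must lie on the boundary of the orbit space, and we create the required boundary by earlier surgeries. Points support arcs, and these arcs support further arcs. A convexity argument shows that finite scaffolds of this kind reach every open set, at every stage.

Second, the Schwarzschild metric has a negative mode \cite{GPY}. Along an arc, this mode produces a number of negative eigenvalues of the order of $p$. This is the Gregory--Laflamme instability \cite{GL}. Eigenvalues therefore keep crossing zero as $p$ grows. By counting crossings, we find integers $p$ for which the linearized equation is uniformly invertible and $\Z_p$ acts freely.

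\section{Preliminary}\label{prelim}

Until the proof of Corollary \ref{signs}, we fix $k\geq21$, $m=k+1$, $n=2k+1$ and $\lambda=n-1$.

\subsection{Torus actions and cores}\label{cores}
Let $\Lambda\subset\mathbb{Q}^m$ be a lattice and $T=\R^m/2\pi\Lambda$. A closed connected $T$-manifold $M^n$ is \emph{locally standard} if each orbit has a neighborhood modeled on $\mathbb{C}^a\times T^{m-a}\times\R^{k-a}$, for some basis of $\Lambda$. Then $X=M/T$ is a manifold with corners, with boundary defining functions $x_i=|z_i|$. We denote its interior by $X^\circ$. Over an open facet, the isotropy group is a circle generated by a primitive \emph{facet vector} in $\Lambda$. All tensors and submanifolds of $M$ are assumed invariant.

A metric $g$ on $M$ induces a metric $h$ on $X$. We identify $v\in\R^m$ with its Killing field, write $|v|$ for its $g$-length, and write $\|v\|$ for its Euclidean norm. Let $u$ be the square root of the Gram determinant of the standard basis of $\R^m$. It is proportional to the volume of the orbits. The metric $h$ and the positive function $u/(x_1\cdots x_a)$ are smooth functions of the Cartesian components of $g$ along the real slice of $\mathbb{C}^a$. Hence they are smooth up to the boundary and invariant under reflection in the facets.

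For a closed submanifold $\Sigma\subset M$ of codimension $d$, put
\[
\cA_v(\Sigma)=\int_\Sigma|v|^{d-2}.
\]
Up to a constant factor, this is the function $u|v|^{k-2}$ if $\Sigma$ is a principal orbit. If $\Sigma$ lies over a curve, it is the length of the curve in the metric $(u|v|^{k-3})^2h$.

Near an open facet $\{x=0\}$ on which $|v|>0$, the length of a graph $q(x)$ has the form $\int xL(x,q,q')\,dx$. The regular solutions of the Euler--Lagrange equation satisfy
\[
L_{q'}=\frac1x\int_0^x tL_q\,dt .
\]
By the contraction principle there is exactly one through each point of the facet, and it depends smoothly on the point and on the metric. It is smooth and even in $x$, so its preimage in $M$ is smooth. The variations of these solutions are exactly the bounded Jacobi fields; the other Jacobi fields grow logarithmically.

Thus an open facet has a $(k-1)$-parameter family of \emph{normal geodesics}, and so does a point or a curve in $X^\circ$. A geodesic arc normal to two such objects at its ends is \emph{nondegenerate} if the two families meet transversally along it in the $(2k-2)$-dimensional space of nearby geodesics.

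A \emph{$v$-core} is either
\begin{itemize}
\item a nondegenerate critical point of $u|v|^{k-2}$ in $X^\circ$, or
\item an embedded nondegenerate geodesic arc of $(u|v|^{k-3})^2h$, with interior in $X^\circ$, normal to open facets at both ends.
\end{itemize}
The preimage of a $v$-core is a closed submanifold of codimension $d=k$ or $d=k-1$. It is a nondegenerate critical point of $\cA_v$ among invariant submanifolds.

\subsection{The linearized Einstein equation}
For a symmetric $2$-tensor $\gamma$, put $\bar\gamma=\gamma-\frac12(\tr\gamma)g$ and $B\gamma=\delta\bar\gamma$. Let $\Delta_L=\nabla^*\nabla+\cdots$ be the Lichnerowicz Laplacian. The linearization of $e(g)=\Ric_g-\lambda g$ is
\[
D=\tfrac12P-\delta^*B,\qquad P=\Delta_L-2\lambda;
\]
see \cite[Chapter 1]{Besse}. For every metric we have
\begin{equation}\label{ident}
D(\mathcal L_Vg)=\mathcal L_Ve,\qquad BD\gamma=e*\nabla\gamma+\nabla e*\gamma,\qquad \langle D\gamma,\bar\gamma'\rangle_{L^2}=\langle\bar\gamma,D\gamma'\rangle_{L^2}.
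\end{equation}
These follow from diffeomorphism invariance, the Bianchi identity $Be=0$, and the fact that $P$ commutes with $\gamma\mapsto\bar\gamma$. We call an Einstein metric on $M$ \emph{nondegenerate} if $P$ is injective on invariant tensors. On Ricci-flat spaces we use the same notation with $\lambda$ replaced by $0$.

\subsection{The Schwarzschild metric}
Let $d\geq20$. On $Z=\R^2\times\sphere^{d-1}$ we have the complete Ricci-flat metric
\[
g_Z=f\,d\tau^2+f^{-1}d\rho^2+\rho^2g_{\sphere^{d-1}},\qquad f=1-\rho^{2-d},\quad \rho\geq1,\quad \tau\in\R\Big/\frac{4\pi}{d-2}\Z .
\]
We write $\rho=|z|$ with $z\in\R^d$. All tensors on $Z$ are assumed independent of $\tau$. A bound $O(\rho^a)$ includes the bound $O(\rho^{a-j})$ on the $j$-th derivatives.

Let $\zeta_i=z_i+O(\rho^{3-d})$ be the harmonic coordinate functions. The tensors $\kappa_i=\nabla^2\zeta_i=O(\rho^{1-d})$ are linearly independent, trace-free and divergence-free, and $P\kappa_i=0$. Let $\cK$ be their span.

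The next lemma is a form of linearized black hole uniqueness; compare \cite{Kodama}. We prove it using the cylindrical ansatz of Agostiniani--Mazzieri \cite{AM}.

\begin{lmm}\label{kernel}
If $P\gamma=0$ on $Z$ and $\gamma\to0$ at infinity, then $\gamma\in\cK$.
\end{lmm}

\begin{proof}
The Green function of $\R^d$ gives $\gamma=O(\rho^{2-d})$. The trace and the divergence of $\gamma$ decay and are annihilated by $\nabla^*\nabla$, so they vanish. Hence $D\gamma=0$. We first show that $\gamma=\mathcal L_Vg_Z$ with $V=O(\rho^{3/2})$, treating separately the odd and even parts under $\tau\mapsto-\tau$.

Write $g_Z=N^2d\tau^2+h_0$. An odd tensor is the variation of $N^2(d\tau+A)^2+h_0$ in the direction of a smooth basic $1$-form $A$. The linearized equation is $d^*(N^3dA)=0$. Integration by parts gives $dA=0$. So $A=d\phi$ with $\phi$ bounded, and we take $V=\phi\,\partial_\tau$.

An even tensor is a variation of $(N,h_0)$. Put $c=d-2$, $\tilde g=(1-N^2)^{2/c}h_0$ and $\varphi=\log\frac{1+N}{1-N}$. By \cite[Section 1.3]{AM}, Ricci-flatness gives the following equations with respect to $\tilde g$:
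\begin{gather}
\Ric-\coth\varphi\,\nabla^2\varphi+c^{-1}d\varphi^2=c^{-1}|\nabla\varphi|^2\tilde g,\qquad \Delta\varphi=0,\label{AM1}\\
\Delta|\nabla\varphi|^2-\coth\varphi\,\langle\nabla|\nabla\varphi|^2,\nabla\varphi\rangle=2|\nabla^2\varphi|^2.\label{AM2}
\end{gather}
For $g_Z$ we have $\tilde g=dt^2+g_{\sphere^{d-1}}$ and $\varphi=ct$, with $t\geq0$. The variations of $\tilde g$ and $\varphi$ induced by $\gamma$ are bounded, with all derivatives.

Let $\psi$ be the variation of $|\nabla\varphi|^2$. It vanishes at $t=0$, because smoothness and the period of $\tau$ determine $|\nabla N|$ there. By \eqref{AM2}, $\Delta\psi=c\coth(ct)\partial_t\psi$. Comparison with small multiples of the solutions $\pm\cosh(ct)$ gives $\psi=0$.

Subtracting the Lie derivative along a bounded multiple of $\partial_t$, we make the variation of $\varphi$ vanish. Since $\psi=0$, the variation of $\tilde g$ then has no $dt^2$ component. A vector field of size $O(1+t)$ tangent to the spheres removes the mixed components. By parity in $t$, both vector fields are smooth on $Z$. What remains is a family $\xi_t$ of tensors on $\sphere^{d-1}$, even in $t$ and of size $O(1+t)$. By \eqref{AM1},
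\[
\tr\xi'=0,\qquad\delta\xi'=0,\qquad \xi''+c\coth(ct)\,\xi'=2\big(d\Ric(\xi)-c\,\xi\big).
\]
On transverse traceless tensors the right side is $(\nabla^*\nabla+2)\xi$. For $\mu>0$, every nonzero even solution of $y''+c\coth(ct)y'=\mu y$ grows exponentially. So the transverse traceless part of $\xi$ vanishes, and the first two equations give $\xi'=0$. Thus $\xi$ is an infinitesimal Einstein deformation of the round sphere with fixed Einstein constant, and hence a Lie derivative \cite[Chapter 12]{Besse}. This produces $V$.

Finally, $B\gamma=0$ gives $\nabla^*\nabla V=0$. Hence $V$ is the sum of a field affine in $z$ and a decaying field. Since $\mathcal L_Vg_Z\to0$, the linear part is a rotation. After subtracting this rotation and a combination of $\partial_\tau$ and the $\nabla\zeta_i$, we have a decaying solution of $\nabla^*\nabla V=0$, which is zero.
\end{proof}

We also consider tensors on $\R^l\times Z$ that do not depend on the first factor. Their additional components are functions and $1$-forms on $Z$, on which $P$ acts as $\nabla^*\nabla$. So Lemma \ref{kernel} still holds. Orthogonality below refers to $L^2(Z)$.

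\begin{lmm}\label{model}
\begin{enumerate}[\rm (a).]
\item The negative eigentensors of $P$ decay exponentially and span a finite-dimensional space $\cN$. There is $c>0$ such that $\langle P\gamma,\gamma\rangle\geq c\|\nabla\gamma\|^2$ for all compactly supported $\gamma\perp\cN\oplus\cK$.
\item Let $2-d<a<0$. If $e=O(\rho^{a-2})$ and $e\perp\cK$, then $P\gamma=2e$ has a unique solution $\gamma=O(\rho^a)$ orthogonal to $\rho^{-2}\cK$. If also $Be=0$, then $D\gamma=e$.
\end{enumerate}
\end{lmm}

\begin{proof}
The identity $\operatorname{div}(f\rho^{-1}\partial_\rho)=(d-2)\rho^{-2}$ gives Hardy's inequality $\|\gamma/\rho\|\leq C\|\nabla\gamma\|$. Since $\Rm=O(\rho^{-d})$, the form of $P$ is a compact perturbation of $\|\nabla\gamma\|^2$ on the completion $\dot H^1$. This gives the statements about $\cN$, and the form is nonnegative on $\cN^\perp$. Orthogonality to $\cK$ is a closed condition in $\dot H^1$, because $\rho\kappa_i\in L^2$. If the inequality in (a) failed, a weak limit would give a nonzero $\gamma\in\dot H^1$ with $\gamma\perp\cN\oplus\cK$ and $P\gamma=0$. It decays by elliptic estimates, contradicting Lemma \ref{kernel}.

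For $2-d<a<0$, the operator $\nabla^*\nabla$ is an isomorphism between the H\"older spaces with weights $\rho^a$ and $\rho^{a-2}$, as on an asymptotically Euclidean manifold. So $P$ has index zero. By Lemma \ref{kernel} its kernel is $\cK$, and its range is therefore $\cK^\perp$. If $Be=0$, then $\nabla^*\nabla B\gamma=BP\gamma=0$, and hence $B\gamma=0$.
\end{proof}

\section{Construction of the local model}\label{local}

Let $(M,g)$ be locally standard with $\Ric_g=\lambda g$. Let $v\in\Lambda$ be primitive, and let $\mathfrak c$ be a $v$-core whose preimage $\Sigma$ has codimension $d$. Assume that the circle $S^1_v$ generated by $v$ acts freely on $\Sigma$, and put $S=\Sigma/S^1_v$.

The isotropy groups act trivially on the normal bundle of $\Sigma$, so it has an invariant orthonormal frame $n_1,\dots,n_d$. Put $r=\frac{d-2}{2}|v|$ on $\Sigma$. The map $(x,y)\mapsto\exp_x(r\sum y_in_i)$ identifies $\Sigma\times\{|y|<\delta_0\}$ with a tube around $\Sigma$. Let $R=|y|$, extended smoothly to $M\setminus\Sigma$ with $R\geq\delta_0$ outside the tube. Along $\Sigma$, the metric $g$ agrees with
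\[
\gf=g_S+r^2(\theta^2+dy^2),
\]
where $r\theta$ is the unit $1$-form dual to $v$.

Suppose that $\Z_p\subset S^1_v$ acts freely on $M$. Put $\eps=1/p$ and $\rho=R/\eps$. Let $M_p$ be obtained from $\{R\geq\eps\}/\Z_p$ by collapsing the $S^1_v$-orbits in $\{R=\eps\}$. The tube becomes a bundle over $S$ with fiber $\{\rho<\delta_0/\eps\}\subset Z$. By the choice of $r$, it carries the smooth metric
\[
\gm=g_S+r^2\big(f(\rho)\,\theta^2+f(\rho)^{-1}dR^2+R^2g_{\sphere^{d-1}}\big).
\]
The manifold $M_p$ is locally standard for the lattice $\Lambda+\Z v/p$. Its orbit space is $X_p=X\setminus\{R<\eps\}$, and the new facet has facet vector $v/p$.

We write $O_*(R)$ for a quantity on the tube that is bounded by $CR$ together with its derivatives of order at most $6$. Here derivatives along $S$ are taken at unit scale, and derivatives along the fibers at scale $R$. Constants may depend on $(M,g,v,\mathfrak c)$ but not on $p$, except that $C(k)$ depends only on $k$.

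\begin{thm}\label{surgery}
Assume that $g$ is nondegenerate. There is a set of \emph{resonant} positive integers, of upper density at most
\[
C(k)\,\frac{\operatorname{length}_h(\mathfrak c)}{\min_{\mathfrak c}|v|},
\]
with the following property. If $p$ is large and not resonant, and $\Z_p$ acts freely on $M$, then $M_p$ carries an invariant nondegenerate metric $g_p$ with $\Ric_{g_p}=\lambda g_p$. Moreover:
\begin{enumerate}[\rm (a).]
\item $g_p\to g$ smoothly on compact subsets of $M\setminus\Sigma$,
\item $g_p=\gm+O_*(R)$ on the tube,
\item $|\Rm_{g_p}|\leq C(1+\eps^{-2}\rho^{-d})$.
\end{enumerate}
\end{thm}

We first construct an approximate solution. We then define the resonant integers, estimate the inverse of $P$, and solve the equation.

\subsection{The approximate metric}
We need the freedom to move $\Sigma$. For a small invariant function $b:\Sigma\to\R^d$, let $\Sigma_b$ be its graph. Choose equivariant diffeomorphisms $\Psi_b$ of $M$, depending smoothly on $b$ and with $\Psi_0=\mathrm{id}$, that carry the tube coordinates of $\Sigma$ to the analogous coordinates of $\Sigma_b$. Put $g_b=\Psi_b^*g$, and define $g_S,r,\theta,\gf,\gm$ using $g_b$. Only finite-dimensional families of functions $b$ will occur.

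Over a chart $s$ of $S$, trivialize the circle bundle so that $\theta=\eps\,d\tau+\alpha_i(s)ds^i$. Put $\sigma=s/\eps$ and $z=y/\eps$. Write a $2$-tensor on the tube as $\eps^2F$, with $F$ expressed in terms of the $d\sigma^i$ and $T^*Z$. We say that the tensor lies in $\cS^a$ if $F$ is smooth up to $\eps=0$ and
\[
|\partial_\eps^i\,\partial_s^j\,(\nabla^Z)^lF|\leq C_{ijl}\,\rho^{a+i-l}\qquad\text{for }\eps\rho<\delta_0 .
\]
Changes of chart and trivialization act on $d\sigma,d\tau$ by linear maps independent of $\eps$. So this class is well defined, as are the Taylor coefficients of $F$ in $\eps$.

Smooth functions of $(s,y)$ lie in $\cS^0$, and $\eps\in\cS^{-1}$. The derivatives $\partial_\sigma=\eps\partial_s$ and $\nabla^Z$ map $\cS^a$ to $\cS^{a-1}$. The $j$-th Taylor coefficient of an element of $\cS^a$ is $O(\rho^{a+j})$, and the remainder after order $j-1$ lies in $\eps^j\cS^{a+j}$.

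At $\eps=0$, with $s$ fixed, $\gm$ becomes the product of a Euclidean space and $(Z,r^2g_Z)$, after replacing $\tau$ by $\tau+\alpha_i\sigma^i$. We use this to regard tensors on $Z$ as tensors on the tube, preserving pointwise norms.

Put $\cE(G)=\eps^2(\Ric_G-\lambda G)$. Suppose that $G-\gm\in\eps\cS^1$, and that $G-g_b\in\cS^{2-d}$ on $\{\rho\geq3\}$. Since $g_b$ is Einstein and $g_Z$ is Ricci-flat, $\cE(G)$ lies in $\cS^{-d}$ and vanishes at $\eps=0$. By the Bianchi identity, its first nonzero Taylor coefficient $e_j=O(\rho^{j-d})$ satisfies $Be_j=0$ on the product. Adding $\eps^j\gamma$ to $G$ changes $e_j$ by $D\gamma$, also computed on the product.

Let $\chi_1(\rho)$ vanish for $\rho\leq2$ and equal $1$ for $\rho\geq3$. We start from
\[
G_0[b]=\gm+\chi_1(g_b-\gf).
\]
Let $e_1$ be the first Taylor coefficient of $\cE(G_0[b])$, and let $\cO[b]:\Sigma\to\cK$ be its fiberwise orthogonal projection to $\cK$.

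\begin{lmm}\label{balance}
We have $\cO[0]=0$. The derivative $\cJ$ of $\cO$ at $0$ is a bijection from smooth invariant $\R^d$-valued functions to smooth invariant $\cK$-valued functions.
\end{lmm}

\begin{proof}
On $\{\rho\geq3\}$ we have $G_0[b]=g_b+\eps^{d-2}\gamma_0$ modulo $\cS^{4-2d}$, where $\gamma_0=r^2R^{2-d}(dR^2-\theta^2)$. With frozen coefficients, $\gamma_0$ solves the flat linearized equation away from $R=0$. Hence
\[
D_{g_b}\gamma_0=R^{1-d}a+O(R^{2-d}),\qquad e_1=\rho^{1-d}a+O(\rho^{3-2d})
\]
for some $a=a(x,y/R)$. Since $\kappa_i=\nabla^2\zeta_i$ is trace-free and $\delta\bar e_1=0$, the divergence theorem shows that $\langle e_1,\kappa_i\rangle$ is a positive multiple of
\[
\Phi_i(x)=\int_{\sphere^{d-1}}\bar a(\partial_{y_i},\partial_R).
\]

We compute $\Phi_i$ by regarding $\overline{D_{g_b}\gamma_0}$ as a divergence-free distribution across $\Sigma$. It is the sum of its pointwise value, which is integrable, and a measure on $\Sigma$. This measure is determined by the operator with frozen coefficients.

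In flat space, with $r=1$, adding a multiple of the Lie derivative of the metric along $R^{3-d}\partial_R$ changes $\gamma_0$ into $R^{2-d}(\frac{1}{d-2}dy^2-\theta^2)$. The trace reversal of this tensor is
\[
-\tfrac1{d-2}R^{2-d}\big(g_\Sigma+(d-2)\theta^2\big),
\]
which is divergence-free. Applying $\frac12\nabla^*\nabla$ and restoring $r$, we find that the measure is a nonzero constant times
\[
|v|^{d-2}\Big(g_\Sigma+(d-2)\frac{v^\flat\otimes v^\flat}{|v|^2}\Big)d\vol_\Sigma .
\]
For an invariant vector field $V$ we have $\langle\nabla_vV,v\rangle=|v|\,V(|v|)$. So the pairing of this measure with $\nabla V$ is the first variation of $\cA_v$ along $V$. The pairing of the integrable part with $\nabla V$ is its limiting flux through $\{R=t\}$ as $t\to0$, which is given by the $\Phi_i$. The two pairings cancel.

Hence $\cO[b]$ is a nowhere vanishing multiple of $\sum_i(\operatorname{grad}\cA_v(\Sigma_b))_i\kappa_i$. The lemma follows because $\Sigma$ is a nondegenerate critical point, and its Jacobi operator is elliptic and self-adjoint.
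\end{proof}

By Lemma \ref{model}(b) there is $\gamma_1[b]=O(\rho^{3-d})$ with $D\gamma_1[b]=\cO[b]-e_1$. For any coefficients $\gamma_j=O(\rho^{j+2-d})$, the metric
\[
G[b]=G_0[b]+\eps\gamma_1[b]+\sum_{j=2}^{d-3}\eps^j\gamma_j
\]
satisfies
\begin{equation}\label{family}
\cE(G[b])\in\eps\,\cO[b]+\eps^2\cS^{2-d},
\end{equation}
smoothly in $b$.

We choose the $\gamma_j$ and a polynomial $b(\eps)$ inductively, starting from zero. Suppose that the error is $\eps^je_j+O(\eps^{j+1})$, where $2\leq j\leq d-3$. By \eqref{family}, adding $\eps^{j-1}\dot b$ to $b(\eps)$ changes $e_j$ by $\cJ\dot b$ and leaves the lower coefficients equal to zero. By Lemma \ref{balance} we can arrange that $e_j\perp\cK$. Lemma \ref{model}(b) then provides $\gamma_j$ with $D\gamma_j=-e_j$. At the end, $\cE(G[b(\eps)])\in\eps^{d-2}\cS^{-2}$.

We record a symmetry of this expansion. The components of $G_0[0]$ in the frame $d\sigma,d\tau,dz$ are unchanged under
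\begin{equation}\label{parity}
(\eps,z)\longmapsto(-\eps,-z).
\end{equation}
Both $\eps\partial_s$ and $\partial_z$ change sign, so $\cE$ preserves this property. The solution operator in Lemma \ref{model}(b) commutes with the isometry $(\sigma,\tau,z)\mapsto-(\sigma,\tau,z)$, so $\eps\gamma_1[0]$ has the property too. Hence the components of $e_2$ are even in $z$, while those of $\kappa_i$ are odd. It follows that $e_2\perp\cK$ and $b(\eps)=O(\eps^2)$. In particular, $G[b(\eps)]$ is invariant under \eqref{parity} to first order in $\eps$.

Using a fixed cutoff in $\delta_0/2\leq R\leq\delta_0$, interpolate between $G[b]$ and $g_b$. This gives a metric $g[b]$ on $M_p$, and we put $g_\eps=g[b(\eps)]$. Since $G[b]-g_b=O(\eps^{d-2})$ in the cutoff region,
\begin{equation}\label{error}
|\nabla^j(\Ric_{g_\eps}-\lambda g_\eps)|\leq C_j\,\eps^{d-2}R^{-2-j}.
\end{equation}
The metric $g_\eps$ has properties (a)--(c) of Theorem \ref{surgery}.

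\subsection{Resonances}
In the rest of this section, $P$ and $D$ refer to $g_\eps$, and $\gm$ is defined using $b(\eps)$. We integrate over $M_p$ with respect to $p\,d\vol$, and $\|\cdot\|$ is the $L^2$ norm. On the tube, $p\,d\vol_{\gm}=\eps^d\,d\mu\,d\vol_Z$ for a smooth measure $\mu$ on $S$. Put $Q(\gamma,\gamma')=\langle P\gamma,\gamma'\rangle$.

Let $\chi(R)$ be a cutoff that equals $1$ near $0$ and is supported in $\{R<\delta\}$, with $\sqrt{1-\chi^2}$ smooth. The small constant $\delta$ will be fixed in Lemma \ref{perp}. For an invariant function $w:S\to\cN\oplus\cK$, put
\[
\hat w=\eps^{-d/2}\chi w,\qquad |w|_\eps=\|w\|+\eps\|\nabla w\| .
\]
Integration over the fibers gives
\begin{equation}\label{reduced}
Q(\hat w,\hat w')=\int_S\Big(A_\eps(\nabla w,\nabla w')+B_\eps(\nabla w,w')+B_\eps(\nabla w',w)+\eps^{-2}C_\eps(w,w')\Big)d\mu .
\end{equation}
The integrands over $Z$ lie in $\cS^{2-2d}$, so they can be differentiated $d-3$ times in $\eps$ under the integral sign. At $\eps=0$ the metric is a product, so there is no mixed term of order $\eps^{-1}$. Thus $A_\eps,B_\eps,C_\eps$ are of class $C^2$ up to $\eps=0$. The form $A_0$ is given by the inner product of $L^2(Z)$, and $C_0(w,w')=r^{-2}\langle P_{g_Z}w,w'\rangle$.

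Let $C'$ be the derivative of $C_\eps$ at $\eps=0$. It vanishes on $\cK\times\cK$, because by \eqref{parity} the corresponding integrand is odd in $z$. Consequently, if $a$ takes values in $\cN$ and $\beta$ in $\cK$, then
\begin{align}
Q(\hat\beta,\hat\beta)&\geq\tfrac12\|\nabla\beta\|^2-C\|\beta\|^2,\label{KK}\\
Q(\hat a,\hat\beta)&=\eps^{-1}\int_SC'(a,\beta)\,d\mu+O\big(|a|_\eps\|\beta\|_{H^1}\big).\label{NK}
\end{align}
For \eqref{NK}, note that $A_0$ and $C_0$ do not couple $\cN$ with $\cK$, and integrate $B_\eps(\nabla a,\beta)$ by parts.

Let $q_p(a,a')=Q(\hat a,\hat a')$ on invariant $\cN$-valued functions. This form involves only the tube, so it is defined for every large integer $p$. We take its eigenvalues with respect to the measure $\mu$ at $b=0$.

\begin{lmm}\label{resonance}
There is $c_1>0$ such that the integers $p$ for which $q_p$ has an eigenvalue in $[-c_1p,c_1p]$ satisfy the density bound in Theorem \ref{surgery}.
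\end{lmm}

\begin{proof}
Let $N_p$ be the number of eigenvalues below $-c_1p$. On the span of the eigenfunctions with eigenvalue at most $c_1p$, formula \eqref{reduced} gives $\|\nabla a\|\leq Cp\|a\|$. When $p$ increases by $1$, the coefficients change by $O(p^{-2})$, and $\eps^{-2}$ increases by $2p+1$. Since $C_0$ is negative definite on $\cN$, on this span we have
\[
q_{p+1}(a,a)\leq(c_1p+C-cp)\|a\|^2
\]
for some $c>0$. Take $c_1=c/3$. By the min-max principle, $N_{p+1}\geq N_p$ for large $p$, and the inequality is strict if $q_p$ has an eigenvalue in $[-c_1p,c_1p]$.

For large $p$ we also have
\[
q_p(a,a)\geq\tfrac12\|\nabla a\|^2-C(k)\,p^2\big(\min_{\mathfrak c}|v|\big)^{-2}\|a\|^2 .
\]
Invariant functions are functions on $\mathfrak c$. If $\mathfrak c$ is a point, then $N_p$ is bounded. If $\mathfrak c$ is an arc, the density of $\mu$ vanishes to first order at its ends, and the one-dimensional Weyl law gives $\limsup N_p/p\leq C(k)\operatorname{length}_h(\mathfrak c)/\min_{\mathfrak c}|v|$.
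\end{proof}

We call these integers resonant. If $p$ is not resonant, every eigenvalue $\varsigma$ of $q_p$ satisfies $|\varsigma|\geq c\,\eps^{-1}(1+\eps^2|\varsigma|)$. Expanding in eigenfunctions, we obtain
\begin{equation}\label{gap}
|a|_\eps\leq C\eps\sup_{a'\neq0}\frac{q_p(a,a')}{|a'|_\eps}.
\end{equation}

\subsection{The linear estimate}
Every tensor on $M_p$ has a unique decomposition
\[
\gamma=\hat a+\hat\beta+\gamma^\perp,
\]
where $a$ takes values in $\cN$, $\beta$ takes values in $\cK$, and $\chi\gamma^\perp$ is orthogonal to $\cN\oplus\cK$ on each fiber. We have $\|a\|+\|\beta\|+\|\gamma^\perp\|\leq C\|\gamma\|$. Hardy's inequality on the fibers gives
\begin{equation}\label{hardy}
\|\gamma/R\|\leq C\|\gamma\|_{H^1}.
\end{equation}

\begin{lmm}\label{perp}
If $\delta$ is small, then for large $p$,
\[
Q(\gamma^\perp,\gamma^\perp)\geq c\|\gamma^\perp\|_{H^1}^2-C\|\gamma^\perp\|^2,\qquad |Q(\hat w,\gamma^\perp)|\leq C|w|_\eps\|\gamma^\perp\|_{H^1}.
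\]
\end{lmm}

\begin{proof}
On the tube, let $Q_0$ be the sum of $\int\langle\nabla^S\gamma,\nabla^S\gamma'\rangle$ and the form of the fiberwise operator $(\eps r)^{-2}P_{g_Z}$, computed with $\gm$. Here $\nabla^S$ differentiates along $S$, using the connection of $g_S$ on the horizontal indices. By Taylor's formula in the classes $\cS^a$, the metric, connection and curvature of $g_\eps$ differ from those used in $Q_0$ by $O(R)$, $O(1)$ and $O(R^{-1})$ respectively. Hence, if $\gamma$ is supported in the tube,
\begin{equation}\label{compare}
|Q(\gamma,\gamma')-Q_0(\gamma,\gamma')|\leq C\int R\Big(|\nabla\gamma|+\frac{|\gamma|}{R}\Big)\Big(|\nabla\gamma'|+\frac{|\gamma'|}{R}\Big).
\end{equation}

For small $\delta$, Lemma \ref{model}(a), \eqref{hardy} and \eqref{compare} give the first inequality with $\chi\gamma^\perp$ in place of $\gamma^\perp$. It also holds for $\sqrt{1-\chi^2}\,\gamma^\perp$, which is supported where the curvature is bounded. The sum of these two values of $Q$ is $Q(\gamma^\perp,\gamma^\perp)+O(\|\gamma^\perp\|^2)$.

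Both $\chi\gamma^\perp$ and $\chi\nabla^S\gamma^\perp$ are fiberwise orthogonal to $\cN\oplus\cK$, and $P_{g_Z}$ preserves this space. So only the commutator $[P_{g_Z},\chi]$ contributes to $Q_0(\hat w,\gamma^\perp)$, and its contribution is $O(\eps^{d/2-1}\|w\|\|\gamma^\perp\|)$. Since $\|R\nabla\hat w\|+\|\hat w\|\leq C|w|_\eps$, the second inequality follows from \eqref{hardy} and \eqref{compare}.
\end{proof}

Put $\|\gamma\|_s=\sum_{j\leq s}\|R^j\nabla^j\gamma\|$. We have $|\nabla^j\Rm|\leq C_jR^{-2-j}$. Elliptic estimates on local covers of balls of radius comparable to $R$ therefore give
\begin{equation}\label{elliptic}
\|\gamma\|_{s+2}\leq C_s\big(\|P\gamma\|_s+\|\gamma\|\big).
\end{equation}

\begin{prop}\label{inverse}
For large nonresonant $p$, we have $\|\gamma\|\leq C\|P\gamma\|$.
\end{prop}

\begin{proof}
Otherwise, along a sequence $p\to\infty$, there are tensors with $\|\gamma\|=1$ and $P\gamma=\varsigma\gamma$, where $\varsigma\to0$. We pass to subsequences without further mention.

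\emph{Step 1: the gauge.} By \eqref{elliptic}, each norm $\|\gamma\|_s$ is bounded. Put $\gamma'=D\gamma=\frac\varsigma2\gamma-\delta^*B\gamma$. By \eqref{ident} and \eqref{error},
\[
D\gamma'=\tfrac\varsigma2\gamma'+O(\eps^{d-6}),\qquad P\gamma'=\varsigma\gamma'+O(\eps^{d-6})\qquad\text{in }L^2 .
\]
If $\|\gamma'\|\to0$, we keep $\gamma$. Otherwise we replace it by $\gamma'/\|\gamma'\|$. In both cases we obtain
\[
\|\gamma\|=1,\qquad\|P\gamma\|+\|D\gamma\|\to0 .
\]

\emph{Step 2: the negative modes.} Decompose $\gamma$ as above, and put $E=\|\beta\|_{H^1}+\|\gamma^\perp\|_{H^1}$. Pairing $P\gamma$ with $\hat a'$ and using \eqref{NK} and Lemma \ref{perp}, we get
\[
q_p(a,a')=-\eps^{-1}\int_SC'(a',\beta)\,d\mu+O\big((1+E)|a'|_\eps\big).
\]
Define an $\cN$-valued function $a_*$ pointwise by $C_0(\,\cdot\,,a_*)=-\eps C'(\,\cdot\,,\beta)$ on $\cN$. Then $\|a_*\|_{H^1}\leq C\eps E$. By \eqref{reduced}, $q_p(a_*,a')$ satisfies the same formula as $q_p(a,a')$. Applying \eqref{gap} to $a-a_*$ gives
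\begin{equation}\label{asmall}
|a|_\eps\leq C\eps(1+E).
\end{equation}

\emph{Step 3: compactness.} Pair $P\gamma$ with $\hat\beta+\gamma^\perp$. By \eqref{KK}, \eqref{NK}, \eqref{asmall} and Lemma \ref{perp},
\[
cE^2\leq C(1+E)+C\eps E^2 .
\]
So $E$ is bounded. Hence $a\to0$ and $\beta\to\beta_\infty$ in $L^2(S)$. Away from $\Sigma$, the tensors $\gamma^\perp$ converge in $L^2_{\rm loc}$ to an invariant solution of $P_g\gamma_\infty=0$. We have $\gamma_\infty\in H^1$ and $\gamma_\infty/R\in L^2$, so the equation holds weakly across $\Sigma$. Since $g$ is nondegenerate, $\gamma_\infty=0$. By \eqref{hardy}, $\|\gamma^\perp\|\to0$. Therefore $\beta_\infty\neq0$.

\emph{Step 4: the translations.} Fix a smooth invariant function $\dot b$. Let $\dot g$ be the derivative of $g[b(\eps)+t\dot b]$ at $t=0$. The corresponding derivative of $g_b$ is $\mathcal L_Vg_b$, for a uniformly smooth vector field $V$. Put
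\[
\kappa=\eps^{1-d/2}\big(\dot g-\mathcal L_{\chi_1V}g_\eps\big).
\]
The tensor in parentheses is supported in the tube and is $O(\eps^{-1}\rho^{1-d})$. Thus $\|\kappa\|\leq C$.

Differentiating \eqref{family} gives $D\dot g=\eps^{-1}\cJ\dot b+O(\rho^{2-d})$ on the tube, and $D\dot g=0$ elsewhere. By \eqref{ident} and \eqref{error}, $D\mathcal L_{\chi_1V}g_\eps=O(\eps^{d-2}R^{-3})$. Hence $\|D\kappa-\widehat{\cJ\dot b}\|\to0$. Since the elements of $\cK$ are trace-free, \eqref{ident} gives
\[
\int_S\langle\cJ\dot b,\beta_\infty\rangle\,d\mu=\lim\langle D\kappa,\bar\gamma\rangle=\lim\langle\bar\kappa,D\gamma\rangle=0 .
\]
As $\cJ$ is surjective, $\beta_\infty=0$. This is a contradiction.
\end{proof}

\subsection{The Einstein metric}

\begin{proof}[Proof of Theorem \ref{surgery}]
We look for $g_p=g_\eps+\gamma$ solving
\begin{equation}\label{gauged}
\Ric_{g_p}-\lambda g_p+\delta^*_{g_p}B_{g_\eps}\gamma=0 .
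\end{equation}
This equation has the form $e(g_\eps)+\frac12P\gamma+N(\gamma)=0$. Here $N(\gamma)$ consists of terms $\gamma*\nabla^2\gamma$, $\nabla\gamma*\nabla\gamma$ and $\Rm*\gamma*\gamma$, with coefficients depending smoothly on $\gamma$.

The union of the torus orbits through a ball of radius comparable to $R$ has measure at least $c\,\eps^{d+2}$. The worst case occurs at the ends of $\mathfrak c$. So for invariant tensors, the local Sobolev inequality gives
\[
\sup R^j|\nabla^j\gamma|\leq C\eps^{-(d+2)/2}\|\gamma\|_{j+n}.
\]
Fix $s\geq2n+10$. On a ball $\|\gamma\|_{s+2}\leq C\eps^{d-2}$, it follows that
\[
\|N(\gamma)-N(\gamma')\|_s\leq C\eps^{-3-d/2}\,\eps^{d-2}\|\gamma-\gamma'\|_{s+2}.
\]
By Proposition \ref{inverse} and \eqref{elliptic}, $\|\gamma\|_{s+2}\leq C\|P\gamma\|_s$. By \eqref{error}, $\|e(g_\eps)\|_s\leq C\eps^{d-2}$. Since $d\geq20$, the contraction principle gives a solution of \eqref{gauged}, smooth by elliptic regularity, with
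\[
R^j|\nabla^j\gamma|\leq C\eps^{d/2-3}\leq C\eps^7\qquad(j\leq8).
\]
As $R\geq\eps$, properties (a)--(c) pass from $g_\eps$ to $g_p$.

Put $e=e(g_p)$. Equation \eqref{gauged} says that $\mathcal L_Vg_p=-2e$, where $V$ is dual to $B_{g_\eps}\gamma$. Apply $D_{g_p}$, and use \eqref{ident} and $B_{g_p}e=0$. This gives $(P_{g_p}+\mathcal L_V)e=0$. As operators from the norm $\|\cdot\|_2$ to $L^2$, both $P_{g_p}+\mathcal L_V$ and $P_{g_p}$ differ from $P$ by $O(\eps^5)$. They are therefore injective. Thus $g_p$ is Einstein and nondegenerate.
\end{proof}

\section{Construction of the sequence of metrics}\label{sequence}

Fix $v_*\in\R^m$ with rationally independent coordinates, close to $(1,\dots,1)$; the required closeness is determined in Lemma \ref{seed}. It lies in no proper rational subspace, so its Killing field has no zeros on any locally standard manifold. Put
\[
w=u|v_*|^{k-3},\qquad \hat h=w^2h .
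\]
In this section, geodesics are those of $\hat h$.

\subsection{The surgery}
Let $(M,g)$ be locally standard, Einstein and nondegenerate.

\begin{lmm}\label{arith}
Let $\mathfrak c_0$ be a $v_0$-core, where $v_0\in\R^m\setminus\{0\}$. There are a primitive $v\in\Lambda$ with direction arbitrarily close to that of $v_0$, and a $v$-core $\mathfrak c$ arbitrarily close to $\mathfrak c_0$ in the smooth topology, such that Theorem \ref{surgery} applies for infinitely many $p$.
\end{lmm}

\begin{proof}
By nondegeneracy, the core persists for all $v$ in an open cone around $v_0$. For a facet vector $e$, the vectors $v\in\Lambda$ with primitive image in $\Lambda/\Z e$ have density $1/\zeta(k)>\frac12$ in every open cone. Hence our cone contains arbitrarily long primitive vectors $v$ that have this property at both ends of the core, if it is an arc, and lie in no isotropy algebra. For such $v$, the circle $S^1_v$ acts freely on $\Sigma$.

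Its isotropy groups on $M$ are finite of order $O(\|v\|)$, and their number is bounded independently of $v$. Let $N$ be the product of their orders. It has $\ell=O(\log\|v\|)$ prime factors. The group $\Z_p$ acts freely whenever $p$ is prime to $N$, and these integers have density at least $1/(\ell+1)$. The resonant integers have upper density $O(1/\|v\|)$, which is smaller when $v$ is long.
\end{proof}

A \emph{thin surgery} along $\mathfrak c_0$ means that we first fix such $v$ and $\mathfrak c$, and then take $p$ as large as we need.

On the tube in $X_p$ we use coordinates $(s,\vartheta,\omega)$. Here $s$ is $h$-arclength on $\mathfrak c$ and is omitted if $\mathfrak c$ is a point, $\vartheta=\int_\eps^Rf^{-1/2}dR$, and $\omega\in\sphere^{d-1}$. Theorem \ref{surgery}(b) gives
\begin{equation}\label{tube}
\begin{gathered}
h_p=ds^2+r^2(d\vartheta^2+R^2d\omega^2)+O_*(R),\qquad u_p=u(s)\sqrt f\,\big(1+O_*(R)\big),\\
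w_p=u(s)\sqrt f\,a(s,\rho)\big(1+O_*(R)\big),\qquad a=\Big(|v_*|^2-(1-f)\frac{\langle v_*,v\rangle^2}{|v|^2}\Big)^{\frac{k-3}2}.
\end{gathered}
\end{equation}
The inner products in $a$ are evaluated on $\mathfrak c$. The function $a$ is nondecreasing in $\rho$. It is bounded away from zero, because $v_*$ is not in the span of $v$ and a facet vector.

\begin{lmm}\label{small}
As $p\to\infty$, the following hold.
\begin{enumerate}[\rm (a).]
\item On $X_p$ we have $h_p\geq(1-o(1))h$ and $u_p\,d\vol_{h_p}=(1+o(1))u\,d\vol_h$. Also $|\xi|_{g_p}\leq(1+o(1))|\xi|_g$ for $\xi\in\R^m$.
\item The inclusion $X_p\to X$ has distortion $o(1)$ and $o(1)$-dense image, and $X\setminus X_p$ has volume $o(1)$.
\item The average of $|W|^{(k-2)/2}$ over $M_p$ converges to its average over $M$.
\end{enumerate}
\end{lmm}

\begin{proof}
The comparisons in (a) hold without error between $\gm$ and $\gf$. So they hold with error $O(\delta)$ on $\{R\leq\delta\}$, while the metrics converge on $\{R\geq\delta\}$. Let $p\to\infty$ and then $\delta\to0$.

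For (b), every point is within distance $C\delta$ of $\{R\geq\delta\}$, and almost minimizing curves between points of this set can be chosen to avoid $\mathfrak c$. This bounds the new distances from above, and (a) bounds them from below.

For (c), put $q=(k-2)/2<d/2$. By Theorem \ref{surgery}(c), the set $\{R\leq\delta\}$ contributes at most $C(\delta^d+\eps^{d-2q})$.
\end{proof}

The next lemma allows later arcs to end on the new facet.

\begin{lmm}\label{normal}
Let $s_0$ range over a compact subset of the interior of $\mathfrak c$. There is $\delta>0$, independent of $p$, such that the normal geodesic from the point $(s_0,0,\omega_0)$ of the new facet is a graph over $\vartheta$ until it reaches $R=\delta$, with
\[
(s,\omega)=(s_0,\omega_0)+O(R).
\]
As $p\to\infty$, it converges to the normal geodesic of $\mathfrak c$ with initial data $(s_0,\omega_0)$. Away from $\mathfrak c$, positions and velocities converge in $C^2$ as functions of $(s_0,\omega_0)$. The same holds, without $s$, if $\mathfrak c$ is a point.
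\end{lmm}

\begin{proof}
Use a chart for $\omega$, and put $\eta=(\eta_1,\eta_2)=(s',R\omega')$. By \eqref{tube}, the length of a graph is $\int\sqrt f\,L\,d\vartheta$, where
\[
L=u(s)\,a(s,\rho)\big(r^2+\eta_1^2+r^2|\eta_2|_\omega^2\big)^{1/2}+O_*(R).
\]
The normal geodesics are the solutions of
\begin{gather*}
L_{\eta_1}=\frac1{\sqrt f}\int_0^\vartheta\sqrt f\,L_s,\qquad L_{\eta_2}=\frac1{R\sqrt f}\int_0^\vartheta\sqrt f\,L_\omega,\\
s=s_0+\int_0^\vartheta\eta_1,\qquad\omega=\omega_0+\int_0^\vartheta\frac{\eta_2}R .
\end{gather*}
For small $\eta$ and $R$, the matrix $L_{\eta\eta}$ is uniformly positive. We have $L_\eta|_{\eta=0}=O(R)$, $L_s=O(1)$ and $L_\omega=O(|\eta|^2+R)$, with the corresponding bounds on derivatives. Also, $f$ is increasing and $\vartheta\leq CR$.

Solve the first two equations for the $\eta$ on their left sides. In the norm $\sup_{R\leq\delta}|\eta|/R$, this defines a map of a fixed ball to itself with Lipschitz constant $O(\delta)$. Its fixed point satisfies $|\eta|\leq CR$, with uniform bounds on three derivatives in $(s_0,\omega_0)$.

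Every subsequential limit as $p\to\infty$ is a geodesic of $\hat h$ with $|\eta|\leq CR$ and $(s,\omega)\to(s_0,\omega_0)$ as $R\to0$. So it is the stated normal geodesic of $\mathfrak c$, and the Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

\subsection{Geodesic hulls}
A \emph{segment} is a compact embedded geodesic arc in $X^\circ$ with no pair of conjugate points. For an open set $O$, let $O^+\supset O$ be the union of all segments with both ends in $O$. This set is open. The \emph{hull} of $O$ is $O\cup O^+\cup O^{++}\cup\cdots$.

We call $x\in X^\circ$ a \emph{source point} if, for some $v_0\neq0$, it is a $v_0$-core and the map
\[
v\longmapsto d\log(u|v|^{k-2})(x)\in T_x^*X
\]
is a submersion at $v_0$. By the implicit function theorem, this condition is stable under small changes of $x$ and $g$.

We call $(M,g)$ \emph{admissible} if it is locally standard, Einstein and nondegenerate, and $X^\circ$ is the hull of a connected open set $\Omega$ of source points.

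\begin{lmm}\label{hull}
Let $O$ be the hull of an open set $\Omega$.
\begin{enumerate}[\rm (a).]
\item Let $Y$ be closed in $X^\circ$ and a finite union of submanifolds of dimension at most $k-2$. Then the hull of $\Omega\setminus Y$, formed in $X^\circ\setminus Y$, is $O\setminus Y$.
\item Let $\psi\in C^\infty(X^\circ)$ have compact superlevel sets. Suppose that at every point outside $O$ there is an $h$-unit vector $e$ with
\begin{equation}\label{barrier}
d\psi(e)=0,\qquad\Hess_h\psi(e,e)+\langle\nabla\psi,\nabla\log w\rangle_h>0 .
\end{equation}
Then $O=X^\circ$.
\end{enumerate}
\end{lmm}

\begin{proof}
Along a segment through $x\notin Y$, the map $\exp_x$ is a local diffeomorphism. So almost every nearby segment through $x$ misses $Y$. Part (a) follows by induction on the number of steps.

For (b), suppose that $X^\circ\setminus O$ is nonempty, and let $x$ maximize $\psi$ on this set. Since $d\psi(e)=0$, the expression in \eqref{barrier} is $\Hess_{\hat h}\psi(e,e)$. So $\psi>\psi(x)$ at both ends of a short segment through $x$ tangent to $e$. These ends lie in $O$, and therefore so does $x$.
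\end{proof}

\begin{lmm}\label{seed}
If $k$ is large and $v_*$ is close to $(1,\dots,1)$, then the unit sphere $\sphere^{2k+1}\subset\mathbb{C}^m$ is admissible.
\end{lmm}

\begin{proof}
On trace-free tensors, $P=\nabla^*\nabla+2$. On multiples of the metric, $P=\nabla^*\nabla-2(n-1)$, and $2(n-1)$ lies strictly between the eigenvalues $n$ and $2(n+1)$. So the sphere is nondegenerate.

We have $X=\Delta^k$, $u=\prod x_i$ and $|v|^2=\sum v_i^2t_i$, where $t_i=x_i^2$. The function $\log(u|v|^{k-2})$ has negative definite Hessian in the affine coordinates $t$. Its critical point is determined by
\[
\frac1{t_i}+(k-2)\frac{v_i^2}{|v|^2}=2m-3\qquad(1\leq i\leq m).
\]
On the connected set $\Omega=\{t_i>1/(2m-3)\text{ for all }i\}$, these equations have the smooth solution $v_i=\big((2m-3-t_i^{-1})/(k-2)\big)^{1/2}$, for which $|v|=1$ at the point $t$. Differentiating in $t$ and using the nondegeneracy of the Hessian gives the submersion property. So $\Omega$ consists of source points.

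Let $\psi=-\sum x_i^{-2\alpha}$ with $\alpha=\sqrt m$. At a point outside $\Omega$, order the numbers $s_i=1/t_i$ so that $s_1\leq\dots\leq s_m$. Then $s_m\geq2m-3$. Choose a unit tangent vector $e$ with $d\psi(e)=0$ that involves only the first three coordinates. Since $\Hess_hx_i=-x_ih$ and $\langle\nabla x_i,\nabla\log u\rangle=x_i^{-1}-mx_i$, we have
\[
\frac1{2\alpha}\Big(\Hess_h\psi(e,e)+\langle\nabla\psi,\nabla\log u\rangle\Big)\geq\sum_is_i^\alpha(s_i-m-1)-(2\alpha+1)s_3^{\alpha+1}.
\]
The term $i=m$ is at least $\frac13s_m^{\alpha+1}$. The negative terms of the sum have total size at most $m(m+1)^{\alpha+1}$, which is $o(s_m^{\alpha+1})$ as $m\to\infty$. If $s_3\geq\frac32(m+1)$, the terms $3\leq i<m$ contribute at least $\frac{m-3}3s_3^{\alpha+1}$ and absorb the last term. Otherwise the last term is also $o(s_m^{\alpha+1})$.

So for large $m$ the right side is at least $\frac14s_m^{\alpha+1}$. Finally, $|\nabla\psi|\leq C(m)s_m^{\alpha+1}$, and $\nabla\log|v_*|\to0$ uniformly as $v_*\to(1,\dots,1)$. Thus \eqref{barrier} holds outside $\Omega$, and Lemma \ref{hull}(b) applies.
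\end{proof}

\begin{prop}\label{preserve}
A thin surgery preserves admissibility.
\end{prop}

\begin{proof}
The function $\psi=\log(u_pR)$ has compact superlevel sets in $X_p^\circ$. We claim that, for large $p$, it satisfies \eqref{barrier} outside a compact set $K\subset X^\circ\setminus\mathfrak c$ independent of $p$.

First consider the tube. There $\psi=\log u(s)+F(\vartheta)+O_*(R)$, where $F=\log(R\sqrt f)$. We have
\[
F'=\frac{\sqrt f}R+(\log\sqrt f)'=\frac1R\Big(\sqrt f+\frac{(d-2)(1-f)}{2\sqrt f}\Big)\geq\frac1R .
\]
Put $A=|\partial_s\log u|$. Choose a unit vector $e$ with $d\psi(e)=0$, tangent to the sphere on which $s$ and $\vartheta$ are constant. By \eqref{tube} and the monotonicity of $a$,
\begin{align*}
\Hess_{h_p}\psi(e,e)&\geq r^{-2}F'\sqrt f/R-C(A+F'),\\
\langle\nabla\psi,\nabla\log w_p\rangle&\geq A^2+r^{-2}F'(\log\sqrt f)'-C(A+F')-CR(A+F')^2 .
\end{align*}
The sum is at least $A^2+r^{-2}F'^2-CR(A+F')^2$. This is positive on $\{R\leq\delta\}$ for a small fixed $\delta$.

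On $\{R\geq\delta\}$, the data converge smoothly up to $\partial X$. Near a boundary point, choose corner coordinates in which $h$ is Euclidean at that point. Both $\psi$ and $\log w_p$ equal $\sum\log x_i$ plus a function bounded in $C^2$. At a nearby point, let $x_1$ be the smallest of the $x_i$, and choose $e$ with $d\psi(e)=dx_1(e)=0$. The expression in \eqref{barrier} is
\[
\sum_i\frac{1-dx_i(e)^2}{x_i^2}+o(x_1^{-2})\geq\frac{1-o(1)}{x_1^2},
\]
where $o(1)$ is small if the neighborhood is small and $p$ is large. Finitely many such neighborhoods cover $\partial X\cap\{R\geq\delta\}$. This proves the claim.

By Lemma \ref{hull}(a), each point of $K$ is reached from $\Omega\setminus\mathfrak c$ by finitely many segments that avoid $\mathfrak c$. Such a configuration persists under small changes of the point and of the metric. The set $\Omega\setminus\mathfrak c$ is connected. By compactness, there is a connected open set $\Omega'\Subset\Omega\setminus\mathfrak c$ whose hull in $X_p^\circ$ contains $K$ for large $p$. For large $p$, it consists of source points of $M_p$. By Lemma \ref{hull}(b), its hull is $X_p^\circ$.
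\end{proof}

\subsection{Scaffolds}
A \emph{scaffold} is a finite sequence $\mathfrak c_1,\dots,\mathfrak c_N$ of points and arcs in $X$ with the following properties.
\begin{itemize}
\item Each point is a $v$-core for some $v$.
\item Each arc is an embedded nondegenerate geodesic. At each end it is normal to an open facet, to an earlier point, or to an earlier arc at an interior point of that arc.
\item The members are disjoint except for these attachments. Two ends coincide only at a point of the scaffold, and then they have different directions.
\end{itemize}

\begin{lmm}\label{realize}
Given a scaffold in an admissible manifold, one can perform $N$ successive thin surgeries whose cores are uniformly as close as we wish to $\mathfrak c_1,\dots,\mathfrak c_N$. An arc that ended on $\mathfrak c_i$ is replaced by one that ends on the facet created at step $i$. For the arcs, the direction of $v$ is as close as we wish to that of $v_*$.
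\end{lmm}

\begin{proof}
The first member is a core. We replace it by the nearby core given by Lemma \ref{arith}. By transversality, the later members can be adjusted one after another so that we still have a scaffold.

Now perform the surgery. By Theorem \ref{surgery}(a), the data converge smoothly away from $\mathfrak c_1$, up to the old facets. By Lemma \ref{normal}, the family of normal geodesics of the new facet converges in $C^1$ to that of $\mathfrak c_1$. So the members $\mathfrak c_2,\dots,\mathfrak c_N$ persist in turn, as nondegenerate critical points or transverse intersections. Near $\mathfrak c_1$, the arcs remain embedded and disjoint by the graph description in Lemma \ref{normal}. We obtain a scaffold with $N-1$ members in $X_p$, and conclude by induction and Proposition \ref{preserve}.
\end{proof}

\begin{lmm}\label{exist}
Let $(M,g)$ be admissible. Let $Y\subset X^\circ$ be a finite union of embedded $(k-2)$-spheres, and let $U\subset X^\circ$ be open and nonempty. Then there is a scaffold in $X^\circ\setminus Y$ whose union contains a simple closed curve meeting $U$.
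\end{lmm}

\begin{proof}
We work in $X^\circ\setminus Y$, and replace $\Omega$ by the connected set $\Omega\setminus Y$. For a set $\cB$ of unit vectors, let $\cB^\perp$ consist of the unit vectors orthogonal to some element of $\cB$ with the same base point. Let $\cB_0$ be the set of unit vectors tangent, at an interior point, to a segment with both ends in $\Omega$. Define $\cB_{i+1}$ by adding to $\cB_i$ the unit vectors tangent, at an interior point, to a segment whose two end velocities lie in $\cB_i^\perp$. These sets are open. Put $\cB=\bigcup\cB_i$.

Very short segments show that $\cB^\perp\subset\cB$. Any two vectors at a point have a common unit normal. Hence $\cB$ is the full unit tangent bundle of an open set $O\supset\Omega$, and the definition gives $O^+=O$. By Lemma \ref{hull}(a), $O=X^\circ\setminus Y$.

Choose a vector of some $\cB_i$ over $U$, and a segment that witnesses its membership. If this segment is of the type defining $\cB_0$, we add its two ends as points of the scaffold. It is then nondegenerate, since its ends are not conjugate.

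Otherwise, choose vectors $\xi_\pm\in\cB_{i-1}$ normal to the segment at its ends, and witnessing segments through them. Let the two ends vary on these geodesics. The Hessian of the length has determinant
\[
q_-(\xi_-)\,q_+(\xi_+)-b(\xi_-,\xi_+)^2 .
\]
Here $q_\pm$ are quadratic forms on the two normal spaces. The bilinear form $b$ is nondegenerate, again because the ends are not conjugate. Since $b$ has rank at least two, this polynomial is not identically zero. So our segment is nondegenerate for generic $\xi_\pm$.

Each of $\xi_\pm$ varies in an open subset of a $(k-2)$-sphere. The choices for which the new segment meets a previously chosen curve, other than at its base point, form a set of dimension at most one. We avoid these choices, and repeat the procedure for the two new segments.

The index decreases at each step, so we obtain a finite embedded tree. It has points of $\Omega$ as leaves on both sides of the first segment. Join two such leaves, one from each side, by a chain of short segments in $\Omega$ in general position. Add these segments and their vertices. Listing all the points first, and then the arcs with each one after those that support it, we obtain the required scaffold.
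\end{proof}

\subsection{Induction}
We regard $\Delta^k$ as a subset of $\R^k$ by central projection. Let $U_1,U_2,\dots$ run through a countable basis of its topology, with each member repeated infinitely often.

\begin{lmm}\label{induction}
Let $k$ be large, and let $\eta_j>0$ be arbitrary. There are admissible manifolds $(M_j,g_j)$, starting with the unit sphere, with lattices $\Z^m=\Lambda_0\subset\Lambda_1\subset\cdots$ and orbit spaces $\Delta^k=X_0\supset X_1\supset\cdots$, such that for $j\geq1$:
\begin{enumerate}[\rm (I).]
\item $M_j$ is obtained from $M_{j-1}$ by finitely many thin surgeries, and the conclusions of Lemma \ref{small} hold between them with errors at most $\eta_j$.
\item $\Lambda_j$ contains a nonzero vector of norm at most $\eta_j$ whose direction is within $\eta_j$ of that of $v_*$.
\item There is an embedded $(k-2)$-sphere $Y_j$ that bounds a disk in $X_{j-1}$, and a loop $\Gamma_j\subset X_{j-1}\setminus X_j$, with linking number $\operatorname{lk}(Y_j,\Gamma_j)=\pm1$.
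\item $Y_1,\dots,Y_j\subset X_j^\circ$. If $U_j$ meets $X_{j-1}$, then $Y_j\subset U_j$.
\end{enumerate}
\end{lmm}

\begin{proof}
The sphere is admissible by Lemma \ref{seed}. Given $M_{j-1}$, let $U=U_j\cap X_{j-1}^\circ$ if this set is nonempty, and let $U=X_{j-1}^\circ$ otherwise. Apply Lemma \ref{exist} with $Y=Y_1\cup\dots\cup Y_{j-1}$. Choose a small $(k-1)$-disk in $U$ that meets the scaffold only at its center, where it crosses the closed curve transversally. Let $Y_j$ be its boundary.

Perform the surgeries of Lemma \ref{realize}, with tubes so thin that they miss $Y_1,\dots,Y_j$ and (I) holds. The vector $v/p$ of a surgery along an arc gives (II). Each core lies in the removed set. An end of a core on an earlier tube can be joined radially to the core of that tube, again inside the removed set. So $X_{j-1}\setminus X_j$ contains a loop $\Gamma_j$ uniformly close to the closed curve of the scaffold, and this loop has the same linking number with $Y_j$.
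\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{induction} with $\sum\eta_j$ sufficiently small. Let $d_j$ be the distance of $X_j$, and put $X=\bigcap X_j$.

\emph{The limit.} By (I), we have $|d_j-d_{j-1}|\leq\eta_j$ on $X_j$, and $d_j\geq\frac12d_i$ on $X_j$ for $j\geq i$. So the $d_j$ converge uniformly on $X$ to a distance $d\geq\frac12d_0$. It induces the topology of $X$ as a compact subset of $\R^k$. By choosing nearby points successively in $X_{j+1},X_{j+2},\dots$, we see that $X$ is $2\sum_{i>j}\eta_i$-dense in $(X_j,d_j)$. Hence $(X_j,d_j)\to(X,d)$, and $d_{GH}(X,\Delta^k)\leq\eta$.

By (II), the closure of $\bigcup\Lambda_j$ contains $\R v_*+\Z^m$, which is dense in $\R^m$. Thus the flat tori $\R^m/2\pi\Lambda_j$ have diameter tending to zero. By (I), $|\xi|_{g_j}\leq2\|\xi\|$ for $\xi\in\R^m$. So the orbits shrink uniformly, and $M_j\to X$.

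The normalized measures $u_j\,d\vol_{h_j}$ converge in total variation to a probability measure $\nu$ on $X$, which is absolutely continuous with respect to the volume of $\Delta^k$. The inclusion $X\to\Delta^k$ is Lipschitz, so the rectifiable dimension of $X$ is at least $k$. Conversely, each $X_j$ is an $\mathrm{RCD}(n-1,n)$ space, since this condition passes to quotients by compact groups of measure-preserving isometries \cite{GKMS}. It has rectifiable dimension $k$, and this dimension is lower semicontinuous under measured Gromov--Hausdorff convergence \cite{Kit}. This proves (i). Part (ii) follows from (I), because the Weyl tensor of the sphere vanishes.

\emph{The fundamental group.} Up to homotopy, each surgery removes a submanifold of codimension at least three from the interior of the orbit space. So $X_j^\circ$ is simply connected, and $\pi_1(M_j)$ is generated by the image of $\Lambda_j$. Facet vectors map to the identity. They generate $\Lambda_0$, and each surgery enlarges the lattice by the new facet vector. Hence $M_j$ is simply connected.

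\emph{Homology.} By (IV), every $Y_i$ lies in $X$. Every $\Gamma_j$ is disjoint from $X$, so linking with $\Gamma_j$ defines a homomorphism $H_{k-2}(X;\Z)\to\Z$. For $i>j$, the sphere $Y_i$ bounds a disk in $X_{i-1}\subset X_j$, so $\operatorname{lk}(Y_i,\Gamma_j)=0$. By (III), the matrix of linking numbers is triangular with diagonal entries $\pm1$. Hence the classes $[Y_i]$ are linearly independent in $H_{k-2}(X;\Z)$.

A nonempty open set $U\subset X$ contains a nonempty set $U_j\cap X$ for infinitely many $j$. For these $j$ it contains $Y_j$. This proves (iii). In particular, no nonempty open set is contractible in $X$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{signs}]
Property (iii) passes from $X$ to $X\times Y$ for any space $Y$, by projecting to $X$. Theorem \ref{main}, together with products with a round $\sphere^3$ of the same Einstein constant, therefore gives positive Einstein examples in every large dimension.

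Let $(M_j^n,g_j)\to X$ be such a sequence, scaled so that $\Ric_{g_j}=(n-1)g_j$. On $\R^2\times M_j$, consider the metric
\[
V\,d\tau^2+V^{-1}d\rho^2+\rho^2g_j,\qquad\rho\geq1,
\]
where $V=1-\rho^{1-n}$ or $V=1+\rho^2-2\rho^{1-n}$, and $\tau$ has period $4\pi/V'(1)$. These metrics are smooth, complete and Einstein, with constants $0$ and $-(n+1)$ respectively. The distance in a warped product is a continuous function of the two base points and the distance in the fiber. So the pointed limit is the corresponding warped product with fiber $X$, which is homeomorphic to $\R^2\times X$. Rescaling gives the stated values of $\lambda$.
\end{proof}

\end{document}
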